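\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Rp}{\mathbb{R}_+^{\times}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Alt}{\mathfrak{A}_6}

\begin{document}

\title{Fundamental groups and Picard groups of hyperfinite factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every subgroup of $\Rp$ is shown to be the fundamental group of a hyperfinite
factor of type $II_1$, whose outer automorphism group can be prescribed
arbitrarily at the same time. In fact every group with a homomorphism into
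$\Rp$ occurs as the Picard group of such a factor, with its trace scaling
homomorphism. The factors have nonseparable predual, they are given explicitly,
and no axiom beyond ZFC is used. We also obtain nonseparable simple unital
AF-algebras with unique trace that have the Elliott invariant of the CAR algebra,
have trivial fundamental group, and are not Morita equivalent to their opposites.
\end{abstract}

\section{Introduction}

The fundamental group $\mathcal{F}(M)$ of a factor $M$ of type $II_1$ consists
of the numbers $t>0$ for which the amplification $M^t$ is isomorphic to $M$.
It goes back to Murray and von Neumann \cite{MN}, who proved that there is only
one hyperfinite $II_1$ factor $R$ with separable predual and deduced that
$\mathcal{F}(R)=\Rp$. Nawata and Watatani \cite{NW1} extended the invariant to
simple unital $C^*$-algebras $A$ with unique trace, as the image of a
homomorphism $T_A$ from the Picard group of $A$ to $\Rp$. A $II_1$ factor $M$ is
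such an algebra, and it has an exact sequence
\[
1\longrightarrow \Out(M)\longrightarrow \Pic(M)
\stackrel{T_M}{\longrightarrow}\mathcal{F}(M)\longrightarrow 1 .
\]

For nonamenable factors these groups are known to be very flexible.
Popa \cite{Po2} realized every countable subgroup of $\Rp$ as the fundamental
group of a factor with separable predual, and Popa and Vaes \cite{PV2} added many
uncountable subgroups. Ioana, Peterson and Popa \cite{IPP} found the first $II_1$
factors without outer automorphisms, and Vaes \cite{Va} realized every countable
group as $\Out(M)$. Starting from Popa's factors, Nawata and Watatani \cite{NW2}
constructed separable nonnuclear $C^*$-algebras with any countable fundamental
group, and they asked about nuclear examples. Their upper bound for
$\mathcal{F}(A)$ comes from the factor $\pi_\tau(A)''$, which is hyperfinite when
$A$ is nuclear. So one would like to know what hyperfiniteness by itself says
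about the sequence above.

Hyperfinite $II_1$ factors with nonseparable predual are not unique, by Widom
\cite{Wi} and Farah and Katsura \cite{FK2}. The closest result to ours is due to
Farah and Hirshberg \cite{FH2}. Assuming Jensen's diamond principle, which is
independent of ZFC, they constructed a hyperfinite $II_1$ factor of density
character $\aleph_1$ that has trivial fundamental group, has no outer
automorphisms, and is not isomorphic to its opposite. Under the same assumption
they had earlier found simple AF-algebras that are not isomorphic to their
opposites \cite{FH1}. We are not aware of an earlier construction in ZFC of a
hyperfinite $II_1$ factor with $\mathcal{F}(M)\neq\Rp$.

We prove here, in ZFC, that hyperfiniteness puts no restriction on the
sequence. For every group $\Pi$ and every homomorphism $T:\Pi\to\Rp$ there is a
hyperfinite $II_1$ factor $M$ with $(\Pic(M),T_M)\cong(\Pi,T)$, and $M$ is not
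Morita equivalent to its opposite (Theorem \ref{thm:main}). There are $2^\kappa$
such factors in every large enough density character $\kappa$. For the trivial
group we can take $\kappa=\aleph_1$, which removes the diamond principle from the
theorem of \cite{FH2}. Inside these factors we find simple AF-algebras with the
Elliott invariant of the CAR algebra that have trivial fundamental group and are
not isomorphic to their opposites (Corollary \ref{cor:AF}). All our examples are
nonseparable, so they do not bear on the separable form of the question in
\cite{NW2}.

The factors are crossed products by amenable groups. We use generalized Bernoulli
actions with atomic base, following Popa and Vaes \cite{PV1}, and combine them
with an action on an infinite measure space, following \cite{PV2} and Deprez
\cite{De}. The rigidity in those papers comes from forms of property (T), which
are not available for amenable groups. We use uncountability in its place. A
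countable family of operators involves only countably many coordinates, and a
single group element moves these coordinates to an independent copy. This element
does the work of the malleable deformation in Popa's cocycle superrigidity theorem
\cite{Po3}. Nonseparability was used as a source of rigidity for free products by
Boutonnet, Drimbe, Ioana and Popa \cite{BDIP}.

\section{Hyperfinite factors and Picard groups}

We fix the terminology. A $II_1$ factor $M$ is {\it hyperfinite} if each finite
subset of $M$ can be approximated arbitrarily well in $\|\cdot\|_2$ by elements of
a finite dimensional subalgebra. This holds in particular if every countable
subset of $M$ lies in a subfactor isomorphic to $R$, as it will in our examples.
The {\it density character} of $M$ is the least cardinality of a
$\|\cdot\|_2$-dense subset.

Let $A$ be a simple unital $C^*$-algebra with unique tracial state $\tau$. Its
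Picard group $\Pic(A)$ is the group of isomorphism classes of $A$-$A$-equivalence
bimodules. Every such bimodule has the form $pA^n$, where $p\in M_n(A)$ is a
projection and $A$ acts on the left through an isomorphism onto $pM_n(A)p$. The
homomorphism $T_A$ sends its class to $(\tau\otimes\Tr)(p)$, and $\mathcal{F}(A)$
is the image of $T_A$; see \cite{NW1}. A unital $C^*$-algebra is Morita equivalent
to $A$ exactly when it is isomorphic to a nonzero corner $pM_n(A)p$.

For a $II_1$ factor $M$, this $\mathcal{F}(M)$ is the group of Murray and von
Neumann. Since projections with equal trace are equivalent, the kernel of $T_M$ is
$\Out(M)$. We shall compute $\Pic(M)$ through the following well-known
description.

\begin{pro}\label{pro:pic}
Let $N$ be a $\sigma$-finite factor of type $II_\infty$ with trace $\Tr$, let
$q\in N$ be a nonzero finite projection, and put $M=qNq$. There is an isomorphism
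$[\theta]\mapsto[\mathcal{E}_\theta]$ of $\Out(N)$ onto $\Pic(M)$ such that
$\Tr\circ\theta=T_M([\mathcal{E}_\theta])^{-1}\Tr$.
\end{pro}

\begin{proof}
Put $\mathcal{E}_\theta=qN\theta(q)$, with right action $\xi\cdot a=\xi\theta(a)$
and inner products $\xi\eta^*$ and $\theta^{-1}(\xi^*\eta)$. The map
$\xi\otimes\eta\mapsto\xi\theta(\eta)$ identifies
$\mathcal{E}_\theta\otimes\mathcal{E}_{\theta'}$ with
$\mathcal{E}_{\theta\theta'}$. Moreover $\mathcal{E}_\theta$ is isomorphic to
$\theta^{-1}(q)Nq$ with the left action given by $\theta^{-1}$. This gives the
formula for $T_M$. It also gives surjectivity, because every isomorphism of $M$
onto a corner $pM_n(M)p$ extends to an automorphism of
$N\cong M\overline{\otimes}B(\ell^2)$. Finally, $\mathcal{E}_\theta$ is trivial if
and only if there is $v\in N$ with $vv^*=q$, $v^*v=\theta(q)$ and
$\theta(a)=v^*av$ for $a\in M$. This happens if and only if $\theta$ is inner.
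\end{proof}

\section{Bernoulli actions of uncountable groups}

Fix a group $\Pi$ and a homomorphism $T:\Pi\to\Rp$. We first let $\Pi$ scale a
measure. Choose a subfield $\Bbbk$ of $\mathbb{R}$ that contains all the numbers
$T(\pi)^{1/5}$, and put $V=\{v\in\Bbbk^6 : v_1+\dots+v_6=0\}$. The alternating
group $\Alt$ acts on $V$ by permuting coordinates, and $\pi\in\Pi$ acts as the
scalar $T(\pi)^{-1/5}$. Put
\[
\Lambda=V\rtimes\Alt,\qquad H=V\rtimes(\Alt\times\Pi)=\Lambda\rtimes\Pi .
\]
Let $(Y,\nu)$ be the hyperplane $\{y\in\mathbb{R}^6: y_1+\dots+y_6=0\}$ with
Lebesgue measure. When $T$ is trivial and $\Bbbk=\mathbb{Q}$, we also allow $Y=V$
with counting measure, and we call this the {\it discrete case}. In both cases $H$
acts on $Y$ by affine maps, $\Lambda$ preserves $\nu$, the translations by
$V\cap\mathbb{Q}^6$ act ergodically, and $\nu(\pi E)=T(\pi)^{-1}\nu(E)$.

Next we encode $H$ in a graph. Fix an uncountable cardinal $\kappa\geq|H|$, viewed
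as a set of ordinals, and an injection $\iota:H\to\kappa$. The set of vertices is
$D=H\times\kappa\times\{0,1\}$. The edges of the first and of the second kind are
\[
\{(h,\xi,0),(h,\eta,1)\}\quad(\xi\leq\eta),\qquad
\{(h,\iota(a),0),(ha,\iota(a),1)\}\quad(a\neq1).
\]
Let $J$ be the set of all vertices and edges, regarded as subsets of $D$ with one
or two elements. The group $H$ acts freely on $J$ by left multiplication in the
first coordinate. A subset $C\subset\kappa$ gives an $H$-invariant colouring of
$J$ with five colour classes: the vertices $(h,\xi,0)$ with $\xi\in C$, those with
$\xi\notin C$, the vertices $(h,\xi,1)$, and the edges of each kind. We name the
colours by five fixed distinct numbers in $(0,1/2)$ and write $p_C(j)$ for the
colour of $j$. Put $\Omega=\{0,1\}^D$, and for $j\in J$ put
\[
U_j=\Big\{\omega\in\Omega:\sum_{d\in j}\omega_d\text{ is odd}\Big\},\qquad
E_j=\{(h,\xi+n,\epsilon):(h,\xi,\epsilon)\in j,\ n=0,1,2,\dots\}.
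\]
The $U_j$ are distinct clopen sets of Haar measure $1/2$, so none of them contains
another. Each $E_j$ is a countably infinite subset of $D$ containing $j$.

Let $S$ be the Mathieu group $M_{11}$. It is simple of order $7920$, all its
automorphisms are inner, and it has a maximal subgroup $S'\cong PSL_2(11)$
\cite{At}. Hence $S'$ is its own normalizer and has trivial centralizer in $S$.
Let
\[
L=C(\Omega,S)
\]
be the group of continuous functions from $\Omega$ to $S$. Each of them depends on
finitely many coordinates, so $L$ is locally finite. For $s\in S$ and a clopen set
$W$, let $s_W\in L$ be equal to $s$ on $W$ and to $1$ elsewhere. These elements
generate $L$. Thus $L$ is generated by copies of $S$, and in particular it is
perfect. For $D'\subset D$ let $L(D')$ be the subgroup of functions that depend
only on coordinates in $D'$. Put
\[
L_j=\{f\in L(E_j): f(U_j)\subset S'\},\qquad I=\bigsqcup_{j\in J}L/L_j .
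\]
The group $H$ acts on $L$ by permuting coordinates, and $hL_jh^{-1}=L_{hj}$. Hence
$L\rtimes H$ acts on $I$. Since $H$ acts freely on $J$, the stabilizer $\Stab(i)$
of $i=gL_j$ in $L\rtimes H$ is $gL_jg^{-1}$.

Let $X=\{0,1\}^I$ with the product $\sigma$-algebra and the product measure
$\mu_C$ for which $\mu_C(x_i=1)=p_C(j)$ when $i\in L/L_j$. We let $L\rtimes H$ act
diagonally on $Z=X\times Y$, where $L$ acts trivially on $Y$, and we put
\[
\Gamma=L\rtimes\Lambda .
\]
This group is amenable and preserves $\mu_C\times\nu$, and
$L\rtimes H=\Gamma\rtimes\Pi$. We shall often use that a group with no finite
orbit on an invariant set $I'\subset I$ acts weakly mixingly on $\{0,1\}^{I'}$.

A {\it countable part} consists of a countable subgroup
$H_0=V_0\rtimes(\Alt\times\Pi_0)$ of $H$ with $V\cap\mathbb{Q}^6\subset V_0$, and
a countable set $K_0\subset\kappa$ that contains $\iota(H_0)$ and is closed under
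$\xi\mapsto\xi+1$. It determines the countable objects
\begin{gather*}
D_0=H_0\times K_0\times\{0,1\},\qquad J_0=\{j\in J:j\subset D_0\},\qquad
L_0=L(D_0),\\
\Lambda_0=V_0\rtimes\Alt,\qquad \Gamma_0=L_0\rtimes\Lambda_0,\qquad
I_0=\bigsqcup_{j\in J_0}L_0/L_j\subset I,
\end{gather*}
and the standard measure spaces $X_0=\{0,1\}^{I_0}$ and $Z_0=X_0\times Y$. Any
countably many elements of $L\rtimes H$, $I$ and $\kappa$ lie in a countable part,
and the union of an increasing sequence of countable parts is a countable part.
Every measurable function on $Z$ factors through some $Z_0$. An identity that
involves group elements is always understood to hold almost everywhere for each
fixed choice of these elements.

\begin{lem}\label{lem:group}
(i) If $i\neq i'$ in $I$, then the orbit $\Stab(i)i'$ is infinite.

(ii) If $D'\cap E_j$ is finite, then $L(D')$ acts on $L/L_j$ with finite
stabilizers.

(iii) For every countable part and every $g\neq1$ in $L\rtimes H$, the set
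$\{x\in X:(gx)|_{I_0}=x|_{I_0}\}$ is null.
\end{lem}

\begin{proof}
(i) Suppose that $P\subset L_j$ has finite index and $g^{-1}Pg\subset L_{j'}$,
where $g\in L$. We must show that $j'=j$ and $g\in L_j$. Let $D'$ be a finite set
that contains $j$, $j'$ and the coordinates on which $g$ depends. Put
$S_\omega=S'$ for $\omega\in U_j$ and $S_\omega=S$ otherwise.

Let $\omega\in\Omega$ and $s\in S_\omega$. Choose disjoint nonempty clopen sets
$W_1,W_2,\dots$ that depend only on $E_j$ and whose points agree with $\omega$ on
$D'\cap E_j$. The elements $s_{W_n}$ belong to $L_j$, so $f=s_{W_n}^{-1}s_{W_m}$
belongs to $P$ for some $n\neq m$. By changing only coordinates of $\omega$ in
$E_j\setminus D'$, we get a point $\tilde\omega\in W_m$. Then
\[
(g^{-1}fg)(\tilde\omega)=g(\omega)^{-1}sg(\omega).
\]
If $\omega\in U_{j'}$, then $\tilde\omega\in U_{j'}$, and so
$g(\omega)^{-1}S_\omega g(\omega)\subset S'$. This forces $\omega\in U_j$ and
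$g(\omega)\in S'$. Hence $j'=j$ and $g(U_j)\subset S'$. If $\omega'$ agrees with
$\omega$ on $E_j$, we make the same change in both points. Since
$g^{-1}fg\in L(E_j)$, we obtain
$g(\omega)^{-1}sg(\omega)=g(\omega')^{-1}sg(\omega')$ for all $s\in S'$.
Therefore $g(\omega)=g(\omega')$, and $g\in L_j$.

(ii) Let $f\in L(D')\cap gL_jg^{-1}$. The set $\{\omega:f(\omega)=1\}$ depends
only on $D'$ and only on $E_j$, hence only on $D'\cap E_j$. Choose finitely many
points of $\Omega$ that realize all patterns on $D'\cap E_j$. Evaluation at these
points is then injective on the group $L(D')\cap gL_jg^{-1}$.

(iii) The weights take only finitely many values, so it suffices to show that $g$
moves infinitely many points of $I_0$. If $g\notin L$, it moves all of them. Let
$g\in L$, let $j\in J_0$ be a vertex, and take $t\in S$ that fails to commute with
some value of $g$. There are infinitely many $d\in D_0\setminus E_j$ on which $g$
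does not depend. For each of them $t_{U_d}^{-1}gt_{U_d}$ depends on $d$, so $g$
moves $t_{U_d}L_j$. These points of $I_0$ are distinct.
\end{proof}

The first paragraph of the next proof follows the computation of conjugacies of
generalized Bernoulli actions in \cite{PV1}.

\begin{lem}\label{lem:conj}
Fix a countable part and $C,C'\subset\kappa$. Let $\delta$ be an automorphism of
$L_0$, and let $\Phi:(X_0,\mu_C)\to(X_0,\mu_{C'})$ be an isomorphism of
probability spaces with $\Phi(gx)=\delta(g)\Phi(x)$ for $g\in L_0$. Then
$C\cap K_0=C'\cap K_0$, and $\Phi$ agrees almost everywhere with an element of
$L_0\rtimes H_0$.
\end{lem}

\begin{proof}
Let $i\in I_0$. By Lemma \ref{lem:group}(i), the $\Stab(i)$-invariant functions on
$X_0$ are the functions of $x_i$, and $\Stab(i)$ is its own commensurator in
$L_0$. The group $\delta(\Stab(i))$ is not ergodic, so some $i'\in I_0$ has a
finite orbit under it. In the same way some $i''$ has a finite orbit under
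$\delta^{-1}(\Stab(i'))$. Then $\Stab(i)i''$ is finite, so $i''=i$. Thus
$\delta(\Stab(i))$ and $\Stab(i')$ are commensurable, and they are equal because
their commensurators are equal. Points are determined by their stabilizers, so
$i\mapsto i'$ is a bijection of $I_0$. The function $\Phi(x)_{i'}$ is
$\Stab(i)$-invariant and nonconstant, and all weights are less than $1/2$. Hence
$\Phi(x)_{i'}=x_i$, and $i\mapsto i'$ carries $p_C$ to $p_{C'}$.

Write $L_0=C(\Omega_0,S)$ with $\Omega_0=\{0,1\}^{D_0}$. Let $\beta:L_0\to S$ be a
nontrivial homomorphism. On each subgroup $\{s_W:s\in S\}$ it is trivial or
bijective, and it cannot be bijective for two disjoint sets $W$, since $S$ is not
abelian. So the sets $W$ for which it is bijective form an ultrafilter of clopen
sets. It follows that $\beta$ is evaluation at a point followed by an inner
automorphism of $S$. Applying this to $\beta(f)=\delta(f)(\omega)$, we get
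\[
\delta(f)(\omega)=a(\omega)f(\psi(\omega))a(\omega)^{-1}.
\]
Taking $f$ constant shows that $a\in L_0$. Then $f\mapsto f\circ\psi$ is an
automorphism of $L_0$, so $\psi$ is a homeomorphism.

For $i\in L_0/L_j$, the set of $\omega$ at which evaluation does not map
$\Stab(i)$ onto $S$ is $U_j$. Hence $\psi^{-1}$ permutes the sets $U_j$,
$j\in J_0$, and carries $p_C$ to $p_{C'}$. In particular it permutes the sets
$U_d$, $d\in D_0$. Thus $\psi(\omega)_d=\omega_{\rho(d)}$ for a permutation $\rho$
of $D_0$, and $\rho$ is an isomorphism between the two coloured graphs.

The connected components for the edges of the first kind are the sets
$\{h\}\times K_0\times\{0,1\}$. On each side of a component, inclusion of
neighbourhoods determines the order of $K_0$. A well-ordered set has no nontrivial
automorphism, so $\rho(h,\xi,\epsilon)=(\rho_1(h),\xi,\epsilon)$ for a permutation
$\rho_1$ of $H_0$. This gives $C\cap K_0=C'\cap K_0$. The edges of the second kind
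give $\rho_1(hh')=\rho_1(h)h'$, so $\rho_1$ is a left translation. Therefore
$\delta$ is conjugation by some $m\in L_0\rtimes H_0$. Then $i'=mi$ for all $i$,
and $\Phi(x)=mx$.
\end{proof}

We turn to cocycles. Below, $\mathcal{G}$ is either a discrete group or the circle
$\mathbb{T}$, and measurable maps into a discrete group are required to have
countable range. We need a standard consequence of weak mixing; see \cite{Po3} and
\cite{Fu}.

\begin{lem}\label{lem:wm}
Let a group $\Sigma$ act on probability spaces $W$ and $W'$, preserving the
measures and weakly mixingly on $W$. Let $f:W\times W'\to\mathcal{G}$ be
measurable. Assume that for each $g\in\Sigma$ there are maps
$a_g,b_g:W'\to\mathcal{G}$ with $f(gw,gw')=a_g(w')f(w,w')b_g(w')$. Then $f$
essentially depends only on $w'$.
\end{lem}

\begin{proof}
Take a bounded bi-invariant metric on $\mathcal{G}$. The distance between
$f(w_1,w')$ and $f(w_2,w')$ is a $\Sigma$-invariant function on
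$W\times W\times W'$. By weak mixing it depends only on $w'$. Since $f$ has
separable range, for each $w'$ and $\varepsilon>0$ it is less than $\varepsilon$
on a set of pairs $(w_1,w_2)$ of positive measure. Hence it vanishes.
\end{proof}

We apply this lemma only to subgroups of $L$. They act trivially on $Y$, so $\nu$
may be replaced by an equivalent probability measure.

\begin{pro}\label{pro:cocycle}
Let $\Gamma'$ be $L$ or $\Gamma$. Let $c(g,\cdot):Z\to\mathcal{G}$,
$g\in\Gamma'$, be measurable maps with $c(gg',z)=c(g,g'z)c(g',z)$. Then there is a
measurable map $\varphi:Z\to\mathcal{G}$ such that, for every $g\in\Gamma'$, the
function $\varphi(gz)c(g,z)\varphi(z)^{-1}$ of $z=(x,y)$ depends only on $y$.
\end{pro}

\begin{proof}
Fix $s\neq1$ in $S$ and distinct limit ordinals $\xi_1,\xi_2,\ldots<\kappa$. Put
$D_*=\{(1,\xi_n,0):n\geq1\}$, and let $\Sigma$ be generated by the $s_{U_d}$ with
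$d\in D_*$. Every $D_*\cap E_j$ is finite. By Lemma \ref{lem:group}(ii), the
countably infinite group $\Sigma$ acts on $I$ with finite stabilizers.

Take a countable part such that $\Sigma\subset L_0$ and $c(g,\cdot)$ factors
through $Z_0$ for all $g\in\Sigma$. Choose $d\in D\setminus D_0$ and put
$k=s_{U_d}$. Then $k$ commutes with $\Sigma$. Since $k\notin L_0$, the sets $I_0$
and $k^{-1}I_0$ are disjoint. Hence $x_1=x|_{I_0}$ and $x_2=(kx)|_{I_0}$ are two
independent copies of the $\Sigma$-space $X_0$. The function $F=c(k,\cdot)$
satisfies
\begin{equation}\label{eq:flip}
F(gx,y)=c(g,x_2,y)F(x,y)c(g,x_1,y)^{-1}\qquad(g\in\Sigma).
\end{equation}
From here we use Popa's untwisting argument \cite{Po3}, in the form given in
\cite{Fu}. By Lemma \ref{lem:wm}, $F$ depends only on $(x_1,x_2,y)$. By the same
lemma, $F(x_1',x_2,y)^{-1}F(x_1,x_2,y)$ does not depend on $x_2$. Fixing a
suitable $x_1'$ by Fubini's theorem, we can write
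$F(x_1,x_2,y)=\psi(x_2,y)\varphi(x_1,y)$. Then \eqref{eq:flip} becomes
\[
\varphi(gx_1,y)c(g,x_1,y)\varphi(x_1,y)^{-1}
=\psi(gx_2,y)^{-1}c(g,x_2,y)\psi(x_2,y),
\]
so both sides depend only on $y$.

Put $c_1(g,z)=\varphi(gz)c(g,z)\varphi(z)^{-1}$. The elements $g\in\Gamma'$ for
which $c_1(g,\cdot)$ depends only on $y$ form a subgroup $P$ containing $\Sigma$.
Suppose that $\Sigma'\subset L\cap P$ is a subgroup with no finite orbit on $I$,
and that $f\in\Gamma'$ satisfies $f\Sigma'f^{-1}\subset P$. Then $f\in P$, by
Lemma \ref{lem:wm} and the identity
\[
c_1(f,gz)=c_1(fgf^{-1},fy)\,c_1(f,z)\,c_1(g,y)^{-1}\qquad(g\in\Sigma').
\]
We use this three times. Let $W\subset\Omega$ be a nonempty clopen set, and let
$\Sigma_W$ be generated by the $s_{W\cap U_d}$ with $d\in D_*$. It commutes with
$\Sigma$, so $\Sigma_W\subset P$. It is infinite and has finite stabilizers by
Lemma \ref{lem:group}(ii). Every $f\in L$ that is equal to $1$ on $W$ commutes
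with $\Sigma_W$, so $f\in P$. As $W$ varies these elements generate $L$, so
$L\subset P$. Finally $L$ is normal in $\Gamma'$, so $P=\Gamma'$.
\end{proof}

\section{New examples}

From the theory of separable factors we need Popa's criterion for the conjugacy of
Cartan subalgebras. It combines Theorem A.1 of \cite{Po1} with Theorem 2.1 and
Corollary 2.3 of \cite{Po2}.

\begin{lem}[Popa]\label{lem:popa}
Let $Q$ be a $II_1$ factor with separable predual, and let $B_1$ and $B_2$ be
Cartan subalgebras of $Q$ that are not unitarily conjugate. Then there are
unitaries $w_n\in B_1$ with $\|E_{B_2}(aw_nb)\|_2\to0$ for all $a,b\in Q$.
\end{lem}

Let $\zeta$ be a normalized $\mathbb{T}$-valued $2$-cocycle on $\Alt$. We pull it
back along the quotient map $\Gamma\to\Alt$. For $C\subset\kappa$ put
\[
B=L^\infty(Z,\mu_C\times\nu),\qquad N=N(C,\zeta)=B\rtimes_{\zeta}\Gamma .
\]
Thus $N$ is generated by $B$ and unitaries $u_g$ with
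$u_gu_{g'}=\zeta(g,g')u_{gg'}$ and $u_gbu_g^*=\sigma_g(b)=b\circ g^{-1}$. We write
$a(g)=E_B(au_g^*)$ for the Fourier coefficients of $a\in N$. The measure
$\mu_C\times\nu$ defines a trace $\Tr$ on $N$. The group $\Pi$ acts on $N$ by
\[
\alpha_\pi(bu_g)=\sigma_\pi(b)u_{\pi g\pi^{-1}},\qquad\text{and}\qquad
\Tr\circ\alpha_\pi=T(\pi)^{-1}\Tr .
\]

A countable part gives subalgebras $B_0=L^\infty(Z_0)$ and
$N_0=B_0\rtimes_\zeta\Gamma_0$. By Lemma \ref{lem:group}(iii), the relative
commutant of $B_0$ in $N$ is $B$, and $\Gamma_0$ acts essentially freely on $Z_0$.
This action is ergodic, because $L_0$ is ergodic on $X_0$ and $\Lambda_0$ is
ergodic on $Y$. Hence $N_0$ is a $II_\infty$ factor with separable predual and
Cartan subalgebra $B_0$. It is injective since $\Gamma_0$ is amenable.

An element of $N$ has only countably many nonzero Fourier coefficients. Hence
every countable subset of $N$ lies in some $N_0$, and $N$ is a $\sigma$-finite
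$II_\infty$ factor. Fix a nonzero projection $q\in L^\infty(Y)$ of finite trace
and put
\[
M(C,\zeta)=qN(C,\zeta)q .
\]
Every $qN_0q$ is isomorphic to $R$ by Connes' theorem \cite{Co}. Therefore
$M(C,\zeta)$ is a hyperfinite $II_1$ factor. Its density character is $\kappa$,
because $|\Gamma|=|I|=\kappa$.

In the next two lemmas $\theta$ is an isomorphism of $N=N(C,\zeta)$ onto
$\tilde N=N(\tilde C,\tilde\zeta)$, and objects belonging to $\tilde N$ carry a
tilde. We call a countable part {\it adapted} to $\theta$ if
$\theta(N_0)=\tilde N_0$. Every countable part is contained in an adapted one.
Indeed, we enlarge it countably many times, alternately to contain the images of
the previous algebras under $\theta$ and $\theta^{-1}$, and take the union.

\begin{lem}\label{lem:cartan}
There is a unitary $u\in\tilde N$ with $u\theta(B)u^*=\tilde B$.
\end{lem}

\begin{proof}
Take an adapted countable part. It is enough to conjugate $\theta(B_0)$ onto
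$\tilde B_0$, since we can then pass to relative commutants. After an inner
perturbation by a unitary of $\tilde N_0$, we may assume that $e=\theta(q)$
belongs to $\tilde B_0$. A unitary conjugacy between $\theta(B_0q)$ and
$\tilde B_0e$ in $e\tilde N_0e$ extends to one between $\theta(B_0)$ and
$\tilde B_0$, by means of matrix units that normalize these Cartan subalgebras.
Suppose that there is no such conjugacy. Lemma \ref{lem:popa} gives unitaries
$w_n\in\theta(B_0q)$ such that $\|w_n(g)\|_2\to0$ for every $g\in\Gamma_0$. Note
that $w_n(g)=0$ for $g\notin\Gamma_0$.

Since $\kappa$ is uncountable, there is $\xi<\kappa$ with $\xi+n\notin K_0$ for
all $n\geq0$. Let $O\subset I$ be the union of the sets $L/L_j$ over the vertices
$j=(h,\xi,0)$, $h\in H$. It is $\Gamma$-invariant and disjoint from $I_0$. By
Lemma \ref{lem:group}(ii), $\Gamma_0$ acts on $O$ with finite stabilizers. Put
\[
Q=L^\infty(\{0,1\}^{I\setminus O}\times Y)\rtimes_{\tilde\zeta}\Gamma
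\supset\tilde N_0,
\]
and let $E_Q:\tilde N\to Q$ be the trace preserving conditional expectation. We
claim that
\begin{equation}\label{eq:mix}
\|E_Q(aw_na^*)\|_2\to0\qquad\text{whenever }a\in\tilde N,\ E_Q(a)=0 .
\end{equation}
We have $w_n=ew_ne$ and $\Tr(e)<\infty$. So by the Kaplansky density theorem it
suffices to treat finite sums of elements $a_1b$, where $a_1\in Q$ and $b$ is a
function of finitely many coordinates in $O$ with integral zero. For two such
functions $b$ and $b'$,
\[
E_Q(bw_nb')=\sum_{g\in\Gamma_0}
\Big(\int b\,\sigma_g(b')\,d\mu_{\tilde C}\Big)w_n(g)\tilde u_g .
\]
The integral vanishes for all but finitely many $g\in\Gamma_0$, because the
stabilizers are finite. This proves \eqref{eq:mix}.

Suppose that $a\in e\tilde Ne$ satisfies $aw_n=w_n'a$ for some unitaries
$w_n'\in eQe$. Then $a_0=a-E_Q(a)$ satisfies the same relations, and
\[
\|E_Q(a_0a_0^*)\|_2=\|E_Q(a_0w_na_0^*)\|_2\to0 .
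\]
Hence $a\in Q$. Taking $w_n'=w_n$, we get $\theta(Bq)\subset Q$. We can then take
$a=\theta(qu_gq)$ for $g\in\Gamma$, with
$w_n'=\theta\big(q\,\sigma_g(\theta^{-1}(w_n)+1-q)\big)\in\theta(Bq)$. It follows
that $e\tilde Ne=\theta(qNq)\subset Q$. This is false, since $eb\notin Q$ for every
nonzero $b$ as above.
\end{proof}

\begin{lem}\label{lem:oe}
Assume that $\theta(B)=\tilde B$. Then $C=\tilde C$, and there are $\pi\in\Pi$ and
a unitary $v\in\tilde N$ such that $\Ad v^*\circ\theta\circ\alpha_\pi^{-1}$ is the
identity on $B$.
\end{lem}

\begin{proof}
The unitary $\theta(u_g)$ normalizes $\tilde B$. By freeness it has the form
$\sum_{\gamma}\tilde u_\gamma\theta(b_{g,\gamma})$, where the $|b_{g,\gamma}|$ are
projections in $B$ with sum $1$. Put $c(g,z)=\gamma$ on the support of
$b_{g,\gamma}$. Then $c$ is a cocycle with values in $\Gamma$. By Proposition
\ref{pro:cocycle} there is $\varphi:Z\to\Gamma$ such that
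\[
c_1(g,y)=\varphi(gz)c(g,z)\varphi(z)^{-1}
\]
depends only on $y$. Define $\tilde\varphi$ and $\tilde c_1$ in the same way from
$\theta^{-1}$. Take any adapted countable part so large that $\varphi$ and
$\tilde\varphi$ factor through $Z_0$ and take values in $\Gamma_0$. We now work
with countable groups and standard spaces.

Since $\theta(B_0)=\tilde B_0$, there is a nonsingular isomorphism $\Delta$ from
$(Z_0,\mu_C\times\nu)$ to $(Z_0,\mu_{\tilde C}\times\nu)$ with
$\theta(b)=b\circ\Delta^{-1}$. It satisfies $\Delta(gz)=c(g,z)\Delta(z)$ for
$g\in\Gamma_0$. Put $\Delta_1(z)=\varphi(z)\Delta(z)$ and
$\tilde\Delta_1(z)=\tilde\varphi(z)\Delta^{-1}(z)$. Preimages of null sets under
these maps are null, and
\begin{equation}\label{eq:equiv}
\Delta_1(gz)=c_1(g,y)\Delta_1(z)\qquad(g\in\Gamma_0).
\end{equation}
For almost every $y$, the map $\delta_y=c_1(\cdot,y)|_{L_0}$ is a homomorphism
into $\Gamma_0$. Its image lies in $L_0$, because $L_0$ is generated by copies of
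$S$, while finite subgroups of $\Lambda$ have order at most $360$. So the
$Y$-component of $\Delta_1$ is $L_0$-invariant, and we can write
\[
\Delta_1(x,y)=(\Phi_y(x),f(y)),\qquad
\Phi_y(gx)=\delta_y(g)\Phi_y(x)\quad(g\in L_0).
\]
Define $\tilde\delta_y$ and $\tilde\Phi_y$ similarly.

We show that Lemma \ref{lem:conj} applies to $\Phi_y$. As $\Delta$ is an orbit
equivalence, $\tilde\Delta_1(\Delta_1(z))=r(z)z$ for a measurable map
$r:Z_0\to\Gamma_0$. Freeness gives
\[
r(gz)g=\tilde\delta_{f(y)}(\delta_y(g))\,r(z)\qquad(g\in L_0).
\]
By Lemma \ref{lem:wm}, $r$ depends only on $y$. Therefore, for almost every $y$,
\[
\tilde\Phi_{f(y)}(\Phi_y(x))=r(y)x,\qquad
\tilde\delta_{f(y)}\circ\delta_y=\Ad r(y)|_{L_0}.
\]
Thus $\Phi_y$ is essentially injective, $\delta_y$ is injective, and
$\tilde\delta_{f(y)}$ is surjective. By symmetry almost every $\tilde\delta_y$ is
injective. Preimages of null sets under $f$ are null, so $\tilde\delta_{f(y)}$,
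and hence $\delta_y$, is an automorphism of $L_0$ for almost every $y$.
Consequently the measures $(\Phi_y)_*\mu_C$ are $L_0$-invariant. Their average
with respect to a probability measure equivalent to $\nu$ is invariant and
absolutely continuous with respect to the ergodic measure $\mu_{\tilde C}$, so it
equals $\mu_{\tilde C}$. Since ergodic measures are extreme,
$(\Phi_y)_*\mu_C=\mu_{\tilde C}$ for almost every $y$.

Lemma \ref{lem:conj} now gives $C\cap K_0=\tilde C\cap K_0$. The countable part
can be arbitrarily large, so $C=\tilde C$. It also gives $\Phi_y(x)=m(y)x$, where
$m$ is a measurable map into the countable group
$L_0\rtimes H_0=\Gamma_0\rtimes\Pi_0$. By \eqref{eq:equiv} and Lemma
\ref{lem:group}(iii),
\[
m(gy)g=c_1(g,y)m(y)\qquad(g\in\Gamma_0).
\]
So the image of $m(y)$ in $\Pi_0$ is $\Lambda_0$-invariant, and it equals a
constant $\pi$. Moreover the map $z\mapsto m(y)^{-1}\Delta_1(z)$ commutes with
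$\Gamma_0$ and has the form $(x,y)\mapsto(x,f_1(y))$. The function $f_1(y)-y$ is
$V_0$-invariant, hence constant. This constant is fixed by $\Alt$, hence zero. We
conclude that
\begin{equation}\label{eq:orbit}
\Delta(z)\in\Gamma_0\pi z\qquad\text{for almost every }z\in Z_0 .
\end{equation}
Thus $\Delta\circ\pi^{-1}$ belongs to the full group of the action of $\Gamma_0$,
and it is implemented by a unitary $v\in\tilde N_0$ normalizing $B$. The
isomorphism $\theta_1=\Ad v^*\circ\theta\circ\alpha_\pi^{-1}$ maps $B$ onto $B$
and is the identity on $B_0$.

Finally we apply the argument above to $\theta_1$ and an arbitrarily large
suitable countable part containing the first one. By \eqref{eq:orbit}, the point
map of $\theta_1$ is given piecewise by countably many elements of $L\rtimes H$.
It does not change the coordinates in the original set $I_0$, so it is the
identity by Lemma \ref{lem:group}(iii). Hence $\theta_1$ is the identity on $B$.
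\end{proof}

It remains to treat the automorphisms that fix $B$ pointwise. We use the following
variant of Laczkovich's theorem on functions with measurable differences
\cite{La}. No regularity in the variable $v$ is assumed.

\begin{lem}\label{lem:diff}
Let $c_v:\mathbb{R}^n\to\mathbb{T}$, $v\in\mathbb{R}^n$, be measurable functions
with $c_{v+w}(y)=c_v(y+w)c_w(y)$. Then $c_v(y)=\chi(v)\varphi(y+v)/\varphi(y)$ for
a measurable function $\varphi:\mathbb{R}^n\to\mathbb{T}$ and a possibly
discontinuous character $\chi$.
\end{lem}

\begin{proof}
The formula $(\mathcal{U}_v\xi)(y)=c_v(y)\xi(y+v)$ defines a unitary
representation of the discrete group $\mathbb{R}^n$ on $L^2(\mathbb{R}^n)$. Let
$\lambda$ be the standard Gaussian measure, and let $w_k\to0$. For each $v$, the
cocycle identity gives
\[
\int|c_{w_k}(y+v)-c_{w_k}(y)|\,d\lambda(y)
=\int|c_v(y+w_k)-c_v(y)|\,d\lambda(y)\to0 .
\]
The left side is a bounded measurable function of $v$, so its integral with
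respect to $d\lambda(v)$ tends to zero. Thus $c_{w_k}(y')-c_{w_k}(y)\to0$ in
measure for $\lambda\times\lambda$. Hence there are $t_k\in\mathbb{T}$ with
$t_kc_{w_k}\to1$ in measure, and then $t_k\mathcal{U}_{w_k}\to1$ strongly. So
$\mathcal{U}$ is continuous as a projective representation.

A continuous projective representation of $\mathbb{R}$ lifts to a continuous
unitary representation \cite{Ba}. The lifts along the $n$ coordinate axes commute,
because the $\mathcal{U}_v$ commute. Hence $\mathcal{U}_v=\chi(v)\mathcal{U}'_v$
with a character $\chi$ and a strongly continuous representation $\mathcal{U}'$.
Together with the multiplication operators, $\mathcal{U}'$ is an irreducible
representation of the Weyl relations. By the Stone--von Neumann theorem it is
conjugate to the translation representation by a unitary that commutes with
$L^\infty(\mathbb{R}^n)$. This unitary is multiplication by the required
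$\varphi$.
\end{proof}

\begin{thm}\label{thm:main}
Let $\Pi$ be a group, $T:\Pi\to\Rp$ a homomorphism, and $\kappa\geq|\Pi|$ an
uncountable cardinal. If $T$ is nontrivial, assume that $\kappa\geq2^{\aleph_0}$.
Then there exist $2^\kappa$ mutually Morita inequivalent hyperfinite $II_1$
factors $M$ of density character $\kappa$, each with an isomorphism
$\Pic(M)\cong\Pi$ that carries $T_M$ to $T$. In particular
\[
\mathcal{F}(M)=T(\Pi),\qquad \Out(M)\cong\ker T .
\]
None of these factors is Morita equivalent to its opposite.
\end{thm}

\begin{proof}
If $T$ is trivial we use the discrete case. Otherwise we take $\Bbbk=\mathbb{R}$.
In both cases $V=Y$ and $|H|\leq\kappa$. The Schur multiplier of $\Alt$ is cyclic
of order $6$ \cite{At}. Choose $\zeta$ whose class has order $3$, and consider the
factors $M(C,\zeta)$ for $C\subset\kappa$. A Morita equivalence between two of
them gives an isomorphism between the corresponding $II_\infty$ factors. So they
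are mutually Morita inequivalent by Lemmas \ref{lem:cartan} and \ref{lem:oe}.

The opposite algebra of $N(C,\zeta)$ is $N(C,\overline\zeta)$. Let $\tilde\zeta$
be $\zeta$ or $\overline\zeta$, and let $\theta:N(C,\zeta)\to N(C,\tilde\zeta)$ be
an isomorphism. By the same two lemmas, after composing with an inner automorphism
and some $\alpha_\pi$, we may assume that $\theta$ is the identity on $B$. Since
$B$ is maximal abelian,
\[
\theta(u_g)=\tilde u_ga_g\qquad(g\in\Gamma)
\]
with unitaries $a_g\in B$. Composing with $\Ad\varphi$ for a unitary
$\varphi\in B$ replaces $a_g(z)$ by $\varphi(gz)a_g(z)\varphi(z)^{-1}$. The
$2$-cocycles are trivial on $L\rtimes V$, so $a$ is a $1$-cocycle on this
subgroup.

By Proposition \ref{pro:cocycle} we may assume that $a_g\in L^\infty(Y)$ for
$g\in L$. Then $g\mapsto a_g$ is a homomorphism from the perfect group $L$ to an
abelian group, so $a_g=1$ on $L$. For $h\in\Lambda$ and $g\in L$ we have
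$u_hu_gu_h^*=u_{hgh^{-1}}$. Applying $\theta$, we see that $a_h$ is $L$-invariant.
Hence $a_h\in L^\infty(Y)$ for all $h\in\Lambda$.

Next we arrange that $a_v=1$ for $v\in V$, using only unitaries
$\varphi\in L^\infty(Y)$. These do not change $a$ on $L$. In the discrete case
this is possible because $V$ acts freely and transitively on the countable set
$Y$. In the other case Lemma \ref{lem:diff} allows us to assume that
$a_v=\chi(v)$ for a character $\chi$ of $V$. For $r\in\Alt$, the relation
$u_ru_v=u_{r(v)}u_r$ gives
\begin{equation}\label{eq:char}
a_r(y+v)=\chi(r(v)-v)\,a_r(y).
\end{equation}
Translation is continuous in measure, so $v\mapsto\chi(r(v)-v)$ is continuous.
Since $\sum_{r\in\Alt}(r(v)-v)=-360v$, the character $\chi$ is continuous. We can
therefore remove it by taking $\varphi=\overline\chi$.

Now \eqref{eq:char} holds with $\chi=1$ in both cases, so each $a_r$ is a scalar.
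These scalars satisfy $\zeta(r,r')a_{rr'}=\tilde\zeta(r,r')a_ra_{r'}$. Since
$\zeta$ and $\overline\zeta$ are not cohomologous, the case
$\tilde\zeta=\overline\zeta$ is impossible. This proves the last assertion. If
$\tilde\zeta=\zeta$, then $r\mapsto a_r$ is a character of the perfect group
$\Alt$, and $\theta$ is the identity.

We have shown that $\pi\mapsto[\alpha_\pi]$ maps $\Pi$ onto $\Out(N(C,\zeta))$.
Suppose that $\alpha_\pi=\Ad u$, and take $g\in\Gamma$ with $u(g)\neq0$. Then
$\sigma_\pi(b)u(g)=\sigma_g(b)u(g)$ for all $b\in B$. By Lemma
\ref{lem:group}(iii) we get $\pi=g$, so $\pi=1$. Hence the map is an isomorphism.
Since $\Tr\circ\alpha_\pi=T(\pi)^{-1}\Tr$, Proposition \ref{pro:pic} completes the
proof.
\end{proof}

Taking $\Pi=G\times\Pi'$ with $T$ the first projection, we see that a subgroup $G$
of $\Rp$ and a group $\Pi'$ can be prescribed independently as $\mathcal{F}(M)$
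and $\Out(M)$. If only the fundamental group is prescribed, the continuum is not
needed.

\begin{cor}
Let $G$ be a subgroup of $\Rp$, and let $\kappa\geq|G|$ be an uncountable
cardinal. Then there exist $2^\kappa$ mutually Morita inequivalent hyperfinite
$II_1$ factors $M$ of density character $\kappa$ with $\mathcal{F}(M)=G$.
\end{cor}

\begin{proof}
Let $\Pi=G$, let $T$ be the inclusion, let $\Bbbk$ be generated by the real fifth
roots of the elements of $G$, and let $\zeta=1$. Then $|H|\leq\kappa$. An
automorphism of $N(C,1)$ that fixes $B$ pointwise preserves $\Tr$. So Lemmas
\ref{lem:cartan} and \ref{lem:oe} and Proposition \ref{pro:pic} show that the
factors $M(C,1)$, $C\subset\kappa$, have the required properties.
\end{proof}

\begin{rem}
For countable $G$ we get density character $\aleph_1$, which is the least possible
by the theorem of Murray and von Neumann. We have not determined whether the
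assumption $\kappa\geq2^{\aleph_0}$ can be dropped from Theorem \ref{thm:main}. It
is used only in order to apply Lemma \ref{lem:diff}.
\end{rem}

We now pass to nuclear $C^*$-algebras. As in \cite{NW2}, we look for a weakly
dense simple subalgebra with unique trace. The following lemma lets us keep it
nuclear.

\begin{lem}\label{lem:car}
Every unital $C^*$-subalgebra $A\cong M_{2^\infty}$ of $R$ is contained in a
weakly dense $C^*$-subalgebra of $R$ isomorphic to $M_{2^\infty}$.
\end{lem}

\begin{proof}
Call a unital subalgebra {\it dyadic} if it is isomorphic to
$M_{2^k}(\mathbb{C})$ for some $k$. Write $A$ as the closure of an increasing
union of dyadic subalgebras $A_n$, $n\geq0$. Let $(x_n)$ be a sequence in the unit
ball of $R$ all of whose tails are $\|\cdot\|_2$-dense in it. We construct dyadic
subalgebras $P_n\supset A_n$, with $P_0=A_0$, and unitaries $w_n\in A_n'\cap R$
such that
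\[
w_nP_nw_n^*\subset P_{n+1},\qquad \|w_n-1\|_2<2^{-n},\qquad
\|x_n-E_{P_{n+1}}(x_n)\|_2<2^{-n}.
\]
Suppose that $P_n$ is given. Since $A_{n+1}'\cap R\cong R$, there is an increasing
sequence of dyadic subalgebras $Q_l\supset A_{n+1}$ with weakly dense union. For
some $l$, a unitary $w$ of the factor $A_n'\cap R$ conjugates $A_n'\cap P_n$ into
$A_n'\cap Q_l$. For large $l'\geq l$ there is a unitary $w'\in A_n'\cap Q_{l'}$
with $\|w-w'\|_2<2^{-n}$. We put $w_n=w'^*w$ and $P_{n+1}=Q_{l'}$, taking $l'$ so
large that the third condition also holds.

The products $w_k\cdots w_{n+1}w_n$ converge in $\|\cdot\|_2$, as $k\to\infty$, to
a unitary $v_n\in A_n'\cap R$. We have $v_n=v_{n+1}w_n$ and
$\|v_n-1\|_2\leq2^{1-n}$. Hence the dyadic algebras $v_nP_nv_n^*$ increase,
contain $A_n$, and have weakly dense union. The norm closure of this union is the
required algebra.
\end{proof}

Write $\mathrm{Ell}(A)$ for the ordered group $K_0(A)$ together with the class of
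the unit and the group $K_1(A)$.

\begin{cor}\label{cor:AF}
There exist $2^{\aleph_1}$ mutually Morita inequivalent simple unital AF-algebras
$A$ with unique trace and with norm density character $\aleph_1$ such that
$\mathrm{Ell}(A)\cong\mathrm{Ell}(M_{2^\infty})$, $\mathcal{F}(A)=\{1\}$, and $A$
is not Morita equivalent to $A^{\mathrm{op}}$.
\end{cor}

\begin{proof}
Let $M$ be one of the factors of Theorem \ref{thm:main} for $\Pi=\{1\}$ and
$\kappa=\aleph_1$. Choose an increasing family $(R_\xi)_{\xi<\omega_1}$ of
subfactors isomorphic to $R$ with dense union. By transfinite induction we choose
weakly dense unital subalgebras $A_\xi\cong M_{2^\infty}$ of $R_\xi$ that increase
with $\xi$. This is possible by Lemma \ref{lem:car}, because for $0<\xi<\omega_1$
the norm closure of $\bigcup_{\eta<\xi}A_\eta$ is isomorphic to $M_{2^\infty}$ by
Glimm's theorem \cite{Gl}.

Put $A=\bigcup_{\xi<\omega_1}A_\xi$. It is a simple unital nuclear $C^*$-algebra
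with a unique trace $\tau$ and with the Elliott invariant of $M_{2^\infty}$, and
$\pi_\tau(A)''\cong M$. It has density character $\aleph_1$ and is locally
approximated by full matrix algebras, so it is an inductive limit of full matrix
algebras by \cite{FK1}. By uniqueness of the traces, an isomorphism of one of
these algebras, or of its opposite, onto a corner $pM_n(A)p$ extends to the weak
closures. The remaining assertions therefore follow from Theorem \ref{thm:main}.
\end{proof}

Since $\mathcal{F}(M_{2^\infty})=\{2^n:n\in\mathbb{Z}\}$, the Elliott invariant
does not determine the fundamental group of a nonseparable simple AF-algebra with
unique trace. For separable nonnuclear algebras the corresponding fact was shown
in \cite{NW2}.

\begin{ex}
Let $\Pi=\Rp$ and let $T$ be the identity. Theorem \ref{thm:main} gives a
hyperfinite $II_1$ factor that is isomorphic to all its nonzero corners, as $R$
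is, but has no outer automorphism.

Let $\Pi$ be the free abelian group on the set $\Rp$, and let $T$ be the canonical
surjection. Again $\mathcal{F}(M)=\Rp$. Now $T$ has no section, because $\Rp$ is
divisible. Hence $M\overline{\otimes}B(\ell^2)$ has no one-parameter automorphism
group that scales the trace by $e^{-t}$, even a discontinuous one.
\end{ex}

\end{document}
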